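\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sh}{\mathsf S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\title{Degree and Correlation Immunity of Symmetric Boolean Functions:\\
Polylogarithmic Bounds for Almost All $n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for all $n$ outside a set of density zero, every nonconstant
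symmetric Boolean function of $n$ variables has real degree at least
$n-(\log n)^{10}$. For the same $n$, every symmetric Boolean function other
than the constants and the two parities has a nonzero Fourier coefficient of
order between $1$ and $(\log n)^{10}$, whether or not it is balanced. Both
results are unconditional. The earlier unconditional bounds were powers of $n$,
even for almost all $n$. It follows that, for almost all $k$, symmetric
$k$-juntas on $m$ variables can be learned from uniform examples in time
$m^{(\log k)^{10}}\operatorname{poly}(m,2^k)$, where the previous exponent was
$O(k^{0.525})$.

The proof lets a product $\ell p$ of a small and a large prime do the work of
a prime near $n$. Congruences modulo many primes $p$ force the function to be
periodic on $\ell+1$ short blocks of Hamming weights. Periodicity turns the
congruences into identities over the integers, which we then reduce modulo
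$\ell$. A $2$-adic argument moves a multiple zero of a generating polynomial
from $-1$ to $1$, and this handles unbalanced functions. Unlike primes, the
products $\ell p$ can be found in almost all intervals of polylogarithmic
length.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}
A function $f:\{0,1\}^n\to\{0,1\}$ has the Fourier expansion
\[
  f(x)=\sum_{S\subseteq[n]}\widehat f(S)(-1)^{\sum_{i\in S}x_i}.
\]
We call $|S|$ the \emph{order} of the coefficient $\widehat f(S)$. The largest
order of a nonzero coefficient is the \emph{real degree} $\deg f$. This paper
concerns both ends of the Fourier spectrum when $f$ is symmetric, so that
$f(x)=F_{|x|}$ for a \emph{profile} $F=(F_0,\ldots,F_n)\in\{0,1\}^{n+1}$. Four
profiles are \emph{trivial}: the two constant ones and the two alternating ones,
which are the parities.

At the upper end, Nisan and Szegedy~\cite{NS94} asked how small the degree of a
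nonconstant symmetric function can be. Let $\Delta(n)$ be the largest value of
the \emph{deficit} $n-\deg f$ among such functions. Von zur Gathen and
Roche~\cite{GR97} proved that $\Delta(n)\le n+1-p$ for every prime $p\le n+1$,
and proposed the following.

\begin{conjecture}[von zur Gathen--Roche]\label{conj:gr}
The function $\Delta(n)$ is bounded, and in fact at most $3$.
\end{conjecture}

With the theorem of Baker, Harman, and Pintz~\cite{BHP01}, their argument gives
$\Delta(n)=O(n^{0.525})$. Sun and Wang~\cite{SW26} recently obtained
$\Delta(n)=O(n^{1/3}(\log n)^{2/3})$ without prime gaps. For \emph{almost all}
$n$, meaning all $n$ outside a set of natural density zero, primes still give
more. Jia's theorem~\cite{Jia96} yields $\Delta(n)\le n^{1/20+\eps}$ for almost
all $n$, and a preprint of Li~\cite{Li24} lowers the exponent slightly. A
polylogarithmic bound for almost all $n$ has been available only under
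hypotheses such as the Riemann hypothesis~\cite{Sel43}.

At the lower end, $f$ and $F$ are \emph{correlation immune of order $r$}, or
\emph{$r$-immune}, if $\widehat f(S)=0$ whenever $1\le|S|\le r$. Let $\tau(n)$ be
the least positive integer $r$ such that every $r$-immune profile on
$0,\ldots,n$ is trivial. Then
\begin{equation}\label{eq:delta-tau}
  \Delta(n)\le\tau(n)\le n.
\end{equation}
Indeed, multiplying $(-1)^f$ by $(-1)^{|x|}$ exchanges the coefficients at $S$
and $[n]\setminus S$. So if $n-\deg f>\tau(n)$, the sum of $f$ and parity
modulo $2$ is $\tau(n)$-immune, and hence trivial. Then $f$ is trivial, and it
is constant because the parities have degree $n$.

The quantity $\tau(n)$ also accounts for unbalanced functions, and less is known
about it. Mossel, O'Donnell, and Servedio~\cite{MOS04} bounded it by about
$2n/3$. Kolountzakis, Lipton, Markakis, Mehta, and
Vishnoi~\cite{KMM05,KLMMV09} proved $\tau(n)=O(n/\log n)$, and the possibility
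that $\tau$ is bounded is raised in~\cite{KMM05}. Shpilka and Tal~\cite{ST14}
proved
\begin{equation}\label{eq:st}
  \tau(n)=O\bigl(\Gamma(n)+\sqrt n\bigr)=O(n^{0.525}),
\end{equation}
where $\Gamma(n)$ is the length of the longest prime-free interval in $[1,n]$.
No hypothesis on primes takes \eqref{eq:st} below $\sqrt n$. The corollary on
Fourier degree in~\cite{SW26} is restricted to balanced functions.

\subsection{Main result}
We bound both quantities by a power of $\log n$ for almost all $n$. The
proportion of exceptions decays like a power of the bound.

\begin{theorem}\label{thm:main}
For almost all $n$,
\[
  \Delta(n)\le\tau(n)\le(\log n)^{10}.
\]
Moreover, there are absolute constants $c,C>0$ such that, for all real $X\ge3$
and $r\ge(\log X)^{10}$,
\begin{equation}\label{eq:tail}
  \#\{n\le X:\tau(n)>r\}\le CXr^{-c}.
\end{equation}
\end{theorem}

For example, for each $\eps>0$ the bound $\tau(n)\le n^\eps$ fails for only
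$O_\eps(X^{1-c'})$ integers $n\le X$, with $c'=c'(\eps)>0$. As far as we know, no
unconditional bound of the form $n^{o(1)}$ had been proved for almost all $n$,
either for $\Delta$ or for $\tau$.

The simplest case of the method holds for each individual $n$ and removes the
term $\sqrt n$ from \eqref{eq:st}, at the cost of a logarithm.

\begin{theorem}\label{thm:primes}
Let $n\ge5$ and $1\le r\le n/2$ be integers, and put
$L=\lceil\log_2(n+2)\rceil$. If $[n-r+L,n]$ contains at least $2L$ primes, then
$\tau(n)\le r$. In particular $\tau(n)=O(\Gamma(n)\log n)$.
\end{theorem}

\subsection{Corollaries}

\paragraph{Learning symmetric juntas.}
A symmetric $k$-junta is a symmetric function of an unknown set of $k$ among $m$
Boolean variables. The Fourier algorithm of~\cite{MOS04} identifies it from
uniform examples, with failure probability $\eps$, in time
$m^{\tau(k)}\operatorname{poly}(m,2^k,\log(1/\eps))$;
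see~\cite[Section~2]{KMM05}. This was the original reason for studying $\tau$.
The bound \eqref{eq:st} gives the exponent $O(k^{0.525})$, and
Theorem~\ref{thm:main} gives the following.

\begin{corollary}
For almost all $k$, and for every $m\ge k$, symmetric $k$-juntas on $m$
variables can be learned exactly from uniform examples, with failure
probability at most $\eps$, in time
$m^{(\log k)^{10}}\operatorname{poly}(m,2^k,\log(1/\eps))$.
\end{corollary}

\paragraph{Resilient functions.}
A balanced $r$-immune function is called \emph{$r$-resilient}. Gopalakrishnan,
Hoffman, and Stinson~\cite{GHS93} asked how resilient a symmetric function can be
without being a parity. Theorem~\ref{thm:main} applies directly.

\begin{corollary}
For almost all $n$, the two parities are the only symmetric functions of $n$
variables that are $r$-resilient for some $r\ge(\log n)^{10}$.
\end{corollary}

\paragraph{Cram\'er's conjecture.}
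Cram\'er's conjecture asserts that $\Gamma(n)=O((\log n)^2)$. Under it,
\eqref{eq:st} gives $\tau(n)=O(\sqrt n)$. Theorem~\ref{thm:primes} gives a
polylogarithmic bound with no exceptional set.

\begin{corollary}
Cram\'er's conjecture implies that $\tau(n)=O((\log n)^3)$ for all $n\ge2$.
\end{corollary}

\subsection{Open problems}
Our result falls short of Conjecture~\ref{conj:gr} in two ways. The bound is not
constant, and there is an exceptional set. In particular we do not improve the
unconditional bounds that hold for every $n$. Theorem~\ref{thm:criterion} gives
a sufficient condition for an individual $n$, but verifying it for every $n$
would require very large prime factors in all very short intervals.

It would also be interesting to treat polynomials that map $\{0,\ldots,n\}$ into
$\{0,1,2\}$, or into a larger range as in~\cite{CST17}. The last step of our
proof uses that a Boolean value is an endpoint of the range, and it does not
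extend to that setting.

\subsection{Organization}
Section~\ref{sec:overview} describes the argument and its sources.
Section~\ref{sec:prelim} collects the basic lemmas, and
Section~\ref{sec:primes} proves Theorem~\ref{thm:primes}.
Sections~\ref{sec:blocks}--\ref{sec:ends} prove an elementary criterion that
bounds $\tau(n)$ in terms of products of two primes near $n$.
Section~\ref{sec:counting} shows that most $n$ satisfy it, and
Section~\ref{sec:main} deduces Theorem~\ref{thm:main}.

\section{Overview of the proof}\label{sec:overview}
Let $F$ be $r$-immune, let $\sh$ be the shift, and put $G=(\sh-1)F$. Immunity
gives $(1+\sh)^KG=0$ for $n-r\le K<n$. We want to deduce that $F$ is trivial.

\subsection{A prime near $n$}
If $K=p$ is prime, then $(1+z)^p\equiv1+z^p\pmod p$, so $F_i+F_{i+p}$ does not
depend on $i$. This ties the two ends of the profile together. The congruence
$(1+z)^{p-1}\equiv\sum_{k<p}(-z)^k$ controls what lies between them. In the
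difficult case both ends are zero, and it shows that $\sum_kF_kz^k$ has a
multiple zero at $-1$ modulo $p$. Several primes give a zero of order
$L>\log_2(n+1)$ over $\Z$. Then $2^L$ divides the value $\sum_kF_k$ at $1$, and so
$F=0$. Divisibility arguments of this kind are familiar for polynomials with
small coefficients; see Boyd~\cite{Boy97} and Borwein and
Mossinghoff~\cite{BM00}.

\subsection{A product of two primes}
For $K=\ell p$, reduction modulo $p$ gives
\begin{equation}\label{eq:overview}
  \sum_{j=0}^\ell\binom\ell jG_{i+jp}\equiv0\pmod p .
\end{equation}
These congruences appear in~\cite{KMM05,KLMMV09} in the range $2^\ell<p$, where
they are identities for reasons of size. But the known methods for finding
products $\ell p$ in almost all short intervals need $\ell$ larger than
$\log n$, so that $2^\ell$ is far larger than $p$. We cross this threshold in four
stages.

\begin{enumerate}
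\item \emph{Periodic blocks} (Section~\ref{sec:blocks}). Fix a prime $\ell$. For
all $p$ near $n/\ell$, the congruences \eqref{eq:overview} involve the same
$\ell+1$ short blocks of indices. Any $\ell+1$ of these primes give a triangular
system, which propagates zeros along all the blocks at once. This yields a
short linear recurrence, and then periodicity, on every block.
\item \emph{Change of modulus} (Section~\ref{sec:modulus}). By periodicity, many
different primes $p$ divide the same integers, which must therefore vanish. We
reduce the resulting identities modulo $\ell$. The inner blocks drop out,
because $\ell$ divides $\binom\ell j$ for $0<j<\ell$.
\item \emph{Joining the ends} (Section~\ref{sec:ends}). We now have the
information that a prime near $n$ would have supplied, but only modulo $\ell$.
Combining many primes $\ell$ shows that $F$ is trivial.
\item \emph{Counting} (Section~\ref{sec:counting}). For most $n$, enough primes
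$\ell$ have many primes near $n/\ell$.
\end{enumerate}

The plan of finding a recurrence and proving it periodic comes from Sun and
Wang~\cite{SW26}, who obtain their recurrence analytically near $n/2$. We also
use the pigeonhole count of their Lemma~5.1. Extending a pigeonhole relation by
means of congruences is a method of Perelli and Zannier~\cite{PZ84}. Comparing
two primes to get a period at the ends is from~\cite{KMM05}. The last stage
follows the method of Matom\"aki and Radziwi\l\l~\cite{MR16,MR20}, applied to
products of primes by Ter\"av\"ainen~\cite{Ter16}. The exponent $10$ comes from a
theorem of Matom\"aki and Ter\"av\"ainen~\cite{MT23}.

\subsection{Parameters}
A cluster of $\ell+1$ primes near $n/\ell$ has width about $\ell\log n$. The
recurrence then has order $O(D)$ with $D\approx\ell^3\log n$. The second stage
needs a set of primes with $\sum\log p\approx D^2$, while about $r/\ell$ is
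available. So $r\approx\ell^7(\log n)^2$ suffices, and
$\ell\approx(\log n)^{1.1}$ gives $r\approx(\log n)^{9.7}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
The letters $p$ and $\ell$ denote primes, and $\log$ is the natural logarithm.
Implied constants in $O$ and $\ll$ are absolute. An interval of indices consists
of the integers it contains. For $A(z)=\sum_iA_iz^i$ put
$\|A\|_1=\sum_i|A_i|$, and for a sequence $y$ put
$(A(\sh)y)_k=\sum_iA_iy_{k+i}$ wherever this is defined. The $q$th cyclotomic
polynomial is $\Phi_q$, of degree $\varphi(q)$.

\subsection{Immunity and congruences}
Let $F$ be a profile, and let $\mu=\widehat f(\varnothing)\in\Z[1/2]$ be the mean
of the corresponding function. For a polynomial $a(z)=\sum_ka_kz^k$ of degree at
most $n$, write $\langle a\rangle=\sum_ka_kF_k$. The equations in the next proof
are standard; see~\cite{KLMMV09}.

\begin{lemma}[Immunity]\label{lem:immunity}
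Let $F$ be $r$-immune, with $1\le r<n$.
\begin{enumerate}
\item[(a)] Let $p$ be an odd prime, and let $a\in\Z[z]$ have degree at most $n$.
If $(1+z)^{n-r}$ divides $a$ modulo $p$, then
$\langle a\rangle\equiv\mu\,a(1)\pmod p$.
\item[(b)] If $F$ is constant or alternating on $n-r+1$ consecutive indices,
then $F$ is trivial.
\end{enumerate}
\end{lemma}
\begin{proof}
Fixing $r$ variables does not change the mean of $f$. Setting $i$ of them to one
and the others to zero gives
\[
  \bigl\langle z^i(1+z)^{n-r}\bigr\rangle=2^{n-r}\mu\qquad(0\le i\le r).
\]
Modulo $p$, the polynomial $a$ is an integer combination of these polynomials.
This proves (a). The same equations show that $(\sh-1)(\sh+1)^{n-r}F=0$. This
recurrence has order $n-r+1$ and can be solved in both directions. The trivial
profiles also satisfy it, which proves (b).
\end{proof}

\subsection{Zeros at $1$ and $-1$}

\begin{lemma}[Lifting and moving a zero]\label{lem:zeros}
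Let $\Pi\in\Z[z]$ have degree at most $n$ and $\|\Pi\|_1\le B$, where $B\ge1$.
Let $L$ and $e$ be positive integers.
\begin{enumerate}
\item[(a)] Let $\epsilon\in\{-1,1\}$. If $(z-\epsilon)^L$ divides $\Pi$ modulo
each prime in a set whose product exceeds $Bn^{L-1}$, then it divides $\Pi$.
\item[(b)] If $(z+1)^L$ divides $\Pi$ and $2^L>B(2n)^e$, then $(z^2-1)^e$ divides
$\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $|\Pi^{(j)}(\pm1)|\le Bn^j$. In (a), for $j<L$, the integer
$\Pi^{(j)}(\epsilon)/j!$ is divisible by all the given primes, so it is zero.
In (b) we have $L>e$. For $j<e$, the polynomial $(z+1)^{L-j}$ divides $\Pi^{(j)}$
in $\Z[z]$, so $2^{L-j}$ divides $\Pi^{(j)}(1)$. Since $2^{L-j}>Bn^j$, this value
is zero.
\end{proof}

\subsection{Recurrences}
If $A\in\Q[z]$ has degree $d$ and $A(0)\ne0$, the two-sided rational solutions of
$A(\sh)y=0$ form a space of dimension $d$. Each is determined by any $d$
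consecutive values.

\begin{lemma}[Boolean solutions]\label{lem:boolean}
Let $A\in\Q[z]$ have degree $d\ge1$, with $A(0)\ne0$. If a two-sided solution $y$
of $A(\sh)y=0$ takes values in $\{0,1\}$ at $2d^2$ consecutive indices, then $y$
is periodic and takes values in $\{0,1\}$ everywhere.
\end{lemma}
\begin{proof}
The solutions and their pairwise products span a space of dimension at most
$d+d(d+1)/2\le2d^2$, on which $\sh$ acts invertibly. By the Cayley--Hamilton
theorem, a member of this space that vanishes at $2d^2$ consecutive indices is
zero. Hence $y^2-y=0$. Some window of $d$ consecutive values of $y$ now occurs
twice. Since a window determines the whole solution, $y$ is periodic.
\end{proof}

\subsection{Classical tools}\label{sec:tools}
The following facts are needed only in Section~\ref{sec:counting}. Here
$\rho=\beta+i\gamma$ runs over the nontrivial zeros of the Riemann zeta function,
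with multiplicity, and $y,T\ge3$.
\begin{itemize}
\item \emph{Explicit formula}~\cite[Chapters 15 and 17]{Dav00}. We have
\[
  \sum_{p^k\le y}\log p=y-\sum_{|\gamma|\le T}\frac{y^\rho}\rho
  +O\Bigl(\frac{y\log^2(yT)}T+\log y\Bigr).
\]
Each unit interval in $[-T,T]$ contains $O(\log T)$ ordinates $\gamma$.
\item \emph{Zeros near the line $\beta=1$}~\cite[Section~1]{For02}. For large $T$,
the Vinogradov--Korobov region gives $\beta\le1-(\log T)^{-3/4}$ whenever
$|\gamma|\le T$. For $9/10\le\sigma\le1$,
\begin{equation}\label{eq:density}
  \#\{\rho:\beta\ge\sigma,\ |\gamma|\le T\}
  \ll T^{58.05(1-\sigma)^{3/2}}(\log T)^{15}.
\end{equation}
\item \emph{Mean value theorem}~\cite[Theorem 9.1]{IK04}. For complex $c_m$,
\[
  \int_{-T}^T\Bigl|\sum_{m\le y}c_mm^{-i\xi}\Bigr|^2d\xi
  \ll(T+y)\sum_{m\le y}|c_m|^2 .
\]
\item \emph{Prime pairs}~\cite[Corollary 3.14]{MV07}. For every $k\ge1$, the number
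of $p\le y$ with $p+k$ prime is $\ll(k/\varphi(k))\,y/(\log y)^2$. Also
$\sum_{k\le y}k/\varphi(k)\ll y$.
\end{itemize}

\section{Primes near $n$}\label{sec:primes}

\begin{proof}[Proof of Theorem~\ref{thm:primes}]
Let $F$ be $r$-immune, and let $p\in[n-r+L,n]$ be prime; it is odd.
Lemma~\ref{lem:immunity}(a), applied to $z^i(1+z^p)$, gives
$F_i+F_{i+p}\equiv2\mu\pmod p$ for $0\le i\le n-p$. So $F_i+F_{i+p}$ has a value
$c_p\in\{0,1,2\}$ that does not depend on $i$.

Start from $\sum_{k<p}(-z)^k\equiv(1+z)^{p-1}\pmod p$ and apply the operator
$(z^u/u!)(d/dz)^u$, which preserves $\Z[z]$. For $0\le u<L$ we find that
\[
  a_u(z)=\sum_{k<p}(-1)^k\binom kuz^k
\]
is divisible by $(1+z)^{p-1-u}$ modulo $p$, and $p-1-u\ge n-r$. Hence
$\langle a_u\rangle\equiv\mu\,a_u(1)\pmod p$.

Suppose that $c_p=1$ for some $p$. Since $a_0(1)=1$,
\[
  \sum_{k<p}(-1)^k(2F_k-1)\equiv2\mu-1\equiv0\pmod p .
\]
The left side is a sum of $p$ signs, so it is odd and must equal $\pm p$. Thus
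$F$ alternates on $[0,p-1]$, and it is trivial by Lemma~\ref{lem:immunity}(b).

Otherwise $c_p=2F_0$ for every $p$ in the interval. Replacing $F$ by $1-F$ if
necessary, assume $F_0=0$. Then $\mu\equiv0\pmod p$, and $F_k=0$ for $k\ge p$.
The congruences $\langle a_u\rangle\equiv0$ now say that $(z+1)^L$ divides
$\Pi(z)=\sum_{k\le n}F_kz^k$ modulo $p$. The product of our primes is at least
$(n/2)^{2L}>(n+1)^L$, so $(z+1)^L$ divides $\Pi$ by Lemma~\ref{lem:zeros}(a).
Therefore $2^L$ divides $\Pi(1)$. As $0\le\Pi(1)\le n+1<2^L$, we get $F=0$.

For the last assertion, $2L$ primes occur within distance $O(L\Gamma(n))$ below
$n$. If this distance is too large for the condition $r\le n/2$, use
$\tau(n)\le n$.
\end{proof}

\section{Periodic blocks}\label{sec:blocks}

\subsection{Standing assumptions}
Let $n$ and $h$ be integers with $1\le h\le\sqrt n$, and let $0<\eta\le1$. Put
\[
  N=n-10h,\qquad
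  \cQ_\ell=\{p:N\le\ell p\le N+h\},\qquad
  \theta_\ell=\sum_{p\in\cQ_\ell}\log p .
\]
The expected size of $\theta_\ell$ is $h/\ell$.

\begin{definition}[Admissible primes]\label{def:admissible}
A prime $\ell$ is \emph{admissible} for $(n,h,\eta)$ if
\[
  \ell\ge\log n,\qquad 72\,\ell^7(\log n)^2\le\eta^3h,\qquad
  \theta_\ell\ge\eta h/\ell .
\]
\end{definition}

This section and the next two prove the following criterion.

\begin{theorem}[Criterion]\label{thm:criterion}
There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$
and $1\le h\le\sqrt n$ be integers, and let $0<\eta\le1$. If the product of the
admissible primes exceeds $n^2$, then $\tau(n)\le11h$.
\end{theorem}

Through Section~\ref{sec:ends} we assume these hypotheses, and we fix a profile
$F$ that is $r$-immune with $r=11h$. Thus $n-r=N-h$. In this section and the next
we also fix an admissible prime $\ell$, which is odd since $n$ is large. Put
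\[
  D=\lfloor3\eta^{-1}\ell^3\log n\rfloor .
\]
Admissibility gives $8D^2\le\eta h/\ell$ and $\ell\le n^{1/14}$. Hence
\begin{equation}\label{eq:sizes}
  D\ge\max\bigl(\ell,(\log n)^4\bigr),\qquad
  8D^2\le\min(h,\theta_\ell),\qquad
  p>n^{0.9}>2h\quad(p\in\cQ_\ell).
\end{equation}
For $0\le j\le\ell$, define the real number $x_j$ and the \emph{block} $I_j$ by
\[
  x_j=jN/\ell,\qquad I_j=[x_j+2h,\ x_j+8h].
\]
The definition of $\cQ_\ell$ gives
\begin{equation}\label{eq:location}
  x_j\le jp\le x_j+h\qquad(p\in\cQ_\ell,\ 0\le j\le\ell).
\end{equation}

Suppose that $A\in\Z[z]$ satisfies $A(1)=0$ and $\deg A\le h$, and let
$Y=A(\sh)F$. For $p\in\cQ_\ell$ and $0\le i\le8h$, the polynomial
$z^iA(z)(1+z^p)^\ell$ has degree at most $n$, vanishes at $1$, and is divisible by
$(1+z)^{\ell p}$ modulo $p$. So Lemma~\ref{lem:immunity}(a) gives
\begin{equation}\label{eq:lucas}
  \sum_{j=0}^\ell\binom\ell jY_{i+jp}\equiv0\pmod p
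  \qquad(p\in\cQ_\ell,\ 0\le i\le8h).
\end{equation}

\subsection{The structure of the blocks}

\begin{proposition}[Periodic blocks]\label{prop:blocks}
There is a primitive polynomial $A\in\Z[z]$ with
\[
  A(1)=0,\qquad A(0)\ne0,\qquad\deg A\le2D,\qquad\|A\|_1\le2h,
\]
such that $A(\sh)F$ vanishes on every block. On the block $I_j$, the profile $F$
agrees with a periodic two-sided sequence $y^{(j)}$ that takes values in $\{0,1\}$
and satisfies $A(\sh)y^{(j)}=0$.
\end{proposition}

\subsection{Propagation of zeros}
The next lemma advances a front with one point near each block. We make the front
strictly convex, so that each of its points can be isolated by an arithmetic
progression whose difference lies in $\cQ_\ell$.

\begin{lemma}[Propagation]\label{lem:propagation}
There is a set $T\subseteq[0,N+2h]$ of at most $D$ indices with the following
property. Let $Y$ be an integer sequence on $[0,n-h]$ that satisfies
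\eqref{eq:lucas}, with $|Y_k|\le2h$ for all $k$. If $Y$ vanishes on $T$, then it
vanishes on $[x_j+h,x_j+8h]$ for every $0\le j\le\ell$.
\end{lemma}
\begin{proof}
Put $m=|\cQ_\ell|$. Then $m\ge\theta_\ell/\log n\ge2\ell$ by \eqref{eq:sizes}. The
gaps between consecutive members of $\cQ_\ell$ have total length at most $h/\ell$.
They contain $\lfloor(m-1)/\ell\rfloor\ge m/(2\ell)$ disjoint runs of $\ell$
consecutive gaps. So there are primes $p_0<\cdots<p_\ell$ in $\cQ_\ell$ with
\[
  W:=p_\ell-p_0\le2h/m\le2\eta^{-1}\ell\log n .
\]
Define
\[
  b_j=\sum_{0\le u<j}(p_u+1),\qquad
  T=\{b_j+s:0\le j\le\ell,\ 0\le s<\ell W\}.
\]
The primes are odd, so $p_u<p_u+1<p_{u+1}$. In particular
$jp_0\le b_j\le jp_\ell$, and \eqref{eq:location} gives $x_j\le b_j\le x_j+h$. We
have $|T|\le(\ell+1)\ell W\le D$, and $T\subseteq[0,N+2h]$ because $\ell W\le h$.

For $k\ne j$ in $[0,\ell]$ we claim that
\begin{equation}\label{eq:convex}
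  1\le b_k-b_j-(k-j)p_j\le\ell W .
\end{equation}
If $k>j$, the middle expression is $\sum_{j\le u<k}(p_u+1-p_j)$. If $k<j$, it is
$\sum_{k\le u<j}(p_j-p_u-1)$. In both cases every term lies in $[1,W]$.

We show by induction on $s$ that $Y_{b_j+s}=0$ for all $j$ and all
$0\le s\le8h$. This is the hypothesis when $s<\ell W$. Let $s\ge\ell W$, fix $j$,
and consider the progression
\[
  b_j+s+(k-j)p_j=b_k+s_k\qquad(0\le k\le\ell).
\]
Here $s_j=s$, and $0\le s_k<s$ for $k\ne j$ by \eqref{eq:convex}. The first term is
$s_0\in[0,8h]$, so \eqref{eq:lucas} applies with $p=p_j$ and $i=s_0$. By induction
it reduces to $\binom\ell jY_{b_j+s}\equiv0\pmod{p_j}$. Since $p_j>2h>\ell$, this
forces $Y_{b_j+s}=0$. Finally, $[b_j,b_j+8h]$ contains $[x_j+h,x_j+8h]$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:blocks}}
Let $G=(\sh-1)F$, so that $|G_k|\le1$. There are $(4D+1)^{2D}$ polynomials $B$ of
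degree below $2D$ with coefficients in $\{0,\ldots,4D\}$. The restriction of
$B(\sh)G$ to $T$ takes at most $(16D^2+1)^D<(4D+1)^{2D}$ values. The difference of
two polynomials with the same restriction is a nonzero $B_0\in\Z[z]$ with
$\deg B_0<2D$ and $\|B_0\|_1\le8D^2$, such that $B_0(\sh)G$ vanishes on $T$.

Put $A_*=(z-1)B_0$. Then $\deg A_*\le2D\le h$ and $\|A_*\|_1\le16D^2\le2h$. By
\eqref{eq:lucas} and Lemma~\ref{lem:propagation}, $A_*(\sh)F$ vanishes on each
interval $[x_j+h,x_j+8h]$. Write $A_*=az^vA$, where $a\in\Z$, the polynomial $A$ is
primitive, and $A(0)\ne0$. Since $0\le v\le h$, the sequence $A(\sh)F$ vanishes on
each $I_j$.

Thus $F$ agrees on $I_j$ with a two-sided solution $y^{(j)}$ of $A(\sh)y=0$. The
block has at least $6h$ elements, and $2(\deg A)^2\le8D^2\le h$.
Lemma~\ref{lem:boolean} completes the proof. \qed

\section{Changing the modulus}\label{sec:modulus}
Keep $A$ and $y^{(j)}$ from Proposition~\ref{prop:blocks}. We derive two
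identities over $\Z$ from the congruences modulo the primes in $\cQ_\ell$, and
reduce each of them modulo $\ell$.

\subsection{The two ends}
Call an integer $K\in[N,N+h]$ \emph{matched} if $F_i+F_{i+K}$ has the same value
for all $i\in[2h,7h]$. We denote this value by $c_K$.

\begin{proposition}[Matched products]\label{prop:matched}
The product $\ell p$ is matched for at least two primes $p\in\cQ_\ell$.
\end{proposition}
\begin{proof}
Let $t_0$ be a common period of the $y^{(j)}$, and let $P$ be the monic greatest
common divisor of $A$ and $z^{t_0}-1$. Then $P(\sh)y^{(j)}=0$ for all $j$, and
\[
  P=\prod_{q\in\mathcal O}\Phi_q,\qquad\sum_{q\in\mathcal O}\varphi(q)\le2D,
\]
for a set $\mathcal O$ of positive integers that contains $1$. For $a\in\Z$ define
the two-sided integer sequences
\[
  V_a=(\sh-1)\sum_{j=0}^\ell\binom\ell j\sh^{ja}y^{(j)},\qquad
  V_{a,q}=(P/\Phi_q)(\sh)V_a\quad(q\in\mathcal O).
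\]
Let $p\in\cQ_\ell$ and $2h\le i<7h$. By \eqref{eq:location}, both $i+jp$ and
$i+jp+1$ lie in $I_j$. With $G=(\sh-1)F$ we therefore have
\begin{equation}\label{eq:V}
  (V_p)_i=\sum_{j=0}^\ell\binom\ell jG_{i+jp}\qquad(2h\le i<7h).
\end{equation}
These values are divisible by $p$, by \eqref{eq:lucas} for the polynomial $z-1$.
The sequence $V_p$ is annihilated by $P(\sh)$, and $P$ is a monic integer polynomial
of degree at most $h$ with $P(0)=\pm1$. Hence $p$ divides every entry of $V_p$, and
so every entry of each $V_{p,q}$.

The sequence $(P/\Phi_q)(\sh)y^{(j)}$ is annihilated by $\Phi_q(\sh)$, so it has
period $q$. It follows that $V_{a,q}$ depends only on $a$ modulo $q$. The roots of
$P/\Phi_q$ have modulus one, so $\|P/\Phi_q\|_1\le2^{2D}$, and the entries of
$V_{a,q}$ are at most $2^{2D+\ell}\le2^{3D}$ in absolute value. Thus, if
$V_{a,q}\ne0$, the primes $p\in\cQ_\ell$ with $p\equiv a\pmod q$ have product at
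most $2^{3D}$.

No $p\in\cQ_\ell$ divides any $q\in\mathcal O$, since $p-1>2D\ge\varphi(q)$. So only
reduced residue classes occur, and there are at most $2D$ of them in all. The
primes $p\in\cQ_\ell$ for which some $V_{p,q}$ is nonzero therefore have product at
most $2^{6D^2}<e^{5D^2}$. By \eqref{eq:sizes}, the remaining primes contribute at
least $3D^2>\log n$ to $\theta_\ell$, so there are at least two of them.

Let $p$ be one of these. The polynomials $P/\Phi_q$ generate the unit ideal of
$\Q[z]$, so $V_p=0$. Reducing \eqref{eq:V} modulo $\ell$ gives
$G_i+G_{i+\ell p}\equiv0\pmod\ell$ for $2h\le i<7h$. The left side has absolute
value at most $2<\ell$, so it is zero. This says that $\ell p$ is matched.
\end{proof}

\subsection{Between the ends}
For a sequence $w$ defined on $[5h,N+5h-1]$, put
\[
  w^\circ(z)=\sum_{k=0}^{N-1}w_{5h+k}\,z^k .
\]

\begin{proposition}[Zeros modulo $\ell$]\label{prop:zeros}
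Let $Y=A(\sh)F$. Then $(z^2-1)^{2D+2}$ divides $Y^\circ$ modulo $\ell$.
\end{proposition}
\begin{proof}
Put $j(k)=\lfloor\ell k/N\rfloor$ and
\[
  \Pi(z)=\sum_{k=0}^{N-1}(-1)^{j(k)}\binom{\ell-1}{j(k)}Y_{5h+k}\,z^k .
\]
Since $(-1)^j\binom{\ell-1}j\equiv1\pmod\ell$ for $0\le j<\ell$, we have
$\Pi\equiv Y^\circ\pmod\ell$. It suffices to show that $(z^2-1)^{2D+2}$ divides
$\Pi$ over $\Z$. Note that $\|\Pi\|_1\le N2^\ell\cdot2h\le2^\ell n^2$. Put
$L=\lceil4D\log n\rceil$, so that $L\le h$ by \eqref{eq:sizes}.

Fix $p\in\cQ_\ell$. As $p$ is odd,
\[
  \frac{(1+z^p)^\ell}{1+z}=\sum_{k<\ell p}\omega_kz^k,\qquad
  \omega_k=(-1)^{k+\lfloor k/p\rfloor}\binom{\ell-1}{\lfloor k/p\rfloor}.
\]
This polynomial is congruent to $(1+z)^{\ell p-1}$ modulo $p$. Let $0\le u<L$.
Applying $(z^u/u!)(d/dz)^u$ shows that
\[
  z^{5h}A(z)\sum_{k<\ell p}\binom ku\omega_kz^k
\]
is divisible by $(1+z)^{\ell p-1-u}$ modulo $p$, and $\ell p-1-u\ge N-h=n-r$. The
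displayed polynomial has degree at most $n$ and vanishes at $1$. So
Lemma~\ref{lem:immunity}(a) gives
\begin{equation}\label{eq:moment}
  \sum_{k<\ell p}\binom ku\omega_kY_{5h+k}\equiv0\pmod p .
\end{equation}

The left side of \eqref{eq:moment} does not depend on $p$. To see this, let
$0\le k<\ell p$ and $j=\lfloor k/p\rfloor$. Then $j(k)\ge j$. If $j(k)>j$, which
includes every $k\ge N$, then
\[
  x_{j+1}\le k<(j+1)p\le x_{j+1}+h .
\]
In that case $5h+k\in I_{j+1}$ and $Y_{5h+k}=0$. Hence the left side of
\eqref{eq:moment} equals $(-1)^u\Pi^{(u)}(-1)/u!$.

So $(z+1)^L$ divides $\Pi$ modulo every $p\in\cQ_\ell$. By \eqref{eq:sizes},
\[
  \log(2^\ell n^{L+1})\le6D(\log n)^2<8D^2\le\theta_\ell ,
\]
and Lemma~\ref{lem:zeros}(a) shows that $(z+1)^L$ divides $\Pi$. For large $n$ we
also have
\[
  \log\bigl(2^\ell n^2(2n)^{2D+2}\bigr)\le2.5\,D\log n<L\log2 .
\]
Lemma~\ref{lem:zeros}(b), with $e=2D+2$, finishes the proof.
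\end{proof}

\section{Joining the ends}\label{sec:ends}
We now let $\ell$ vary. The polynomial $A$ depends on $\ell$, so we first replace
it by a single polynomial $z^t-1$ that annihilates both ends of the profile.

\subsection{A common period}

\begin{lemma}[Periodic ends]\label{lem:ends}
There is an even integer $t$ with $2\le t\le h$ such that $F$ has period $t$ on
$[2h,7h]$ and on $[N+3h,N+7h]$. The value $c_K$ is the same for all matched $K$.
\end{lemma}
\begin{proof}
Proposition~\ref{prop:matched} gives two odd matched integers $K_1<K_2$. Put
$t=K_2-K_1$. For $2h\le i\le7h-t$ we have $F_{i+t}+F_{i+K_2}=c_{K_1}$ and
$F_i+F_{i+K_2}=c_{K_2}$, so
\[
  F_{i+t}-F_i=c_{K_1}-c_{K_2}.
\]
Adding the cases $i=2h$ and $i=2h+t$ gives $2|c_{K_1}-c_{K_2}|\le1$. So the right
side is zero, and $F$ has period $t$ on $[2h,7h]$. Since $K_1$ is matched, $F$ also
has period $t$ on $[K_1+2h,K_1+7h]$, which contains $[N+3h,N+7h]$.

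For any matched $K$, average $F_i+F_{i+K}=c_K$ over $5h\le i<5h+t$. This shows that
$c_K$ is the sum of the means of the two periodic patterns, which does not depend
on $K$.
\end{proof}

Fix this $t$ and put $U=(\sh^t-1)F$. Then $U$ vanishes on the set
\[
  J=[5h,6h]\cup[N+5h,N+6h].
\]

\begin{lemma}[Double zeros]\label{lem:double}
The polynomial $U^\circ$ is divisible by $(z^2-1)^2$.
\end{lemma}
\begin{proof}
If a sequence $w$ vanishes on $J$ and $0\le v\le h$, a change of index gives
$(\sh^vw)^\circ=z^{-v}w^\circ$. Let $\ell$ be admissible, with its $D$, $A$ and
$Y=A(\sh)F$. Then $Y$ vanishes on $J\subseteq I_0\cup I_\ell$, and
$A(\sh)U=(\sh^t-1)Y$. Therefore
\[
  A(1/z)\,U^\circ(z)=(z^{-t}-1)\,Y^\circ(z).
\]
Modulo $\ell$, the right side vanishes to order at least $2D+2$ at $1$ and at $-1$,
by Proposition~\ref{prop:zeros}. Since $A$ is primitive, $A(1/z)$ is nonzero modulo
$\ell$, and it vanishes to order at most $2D$ at either point. Hence $(z^2-1)^2$
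divides $U^\circ$ modulo $\ell$.

The polynomial $U^\circ$ does not depend on $\ell$, and $\|U^\circ\|_1\le n$. The
admissible primes have product greater than $n^2$. Apply Lemma~\ref{lem:zeros}(a)
with $L=2$ at both points.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
Put $\epsilon=-1$ if the common value of the $c_K$ is $1$, and $\epsilon=1$ if it is
$0$ or $2$. Define the signs
\[
  Z_k=\epsilon^k(2F_{5h+k}-1),
\]
and put $\sigma=t^{-1}\sum_{0\le k<t}Z_k$, so that $|\sigma|\le1$.

Let $K$ be odd and matched, and let $0\le k<t$. If $c_K=1$, then
$F_{5h+k+K}=1-F_{5h+k}$ and $\epsilon^K=-1$. Otherwise $F_{5h+k+K}=F_{5h+k}$ and
$\epsilon=1$. In both cases $Z_{k+K}=Z_k$.

Since $t$ is even, $Z_{k+t}-Z_k=2\epsilon^kU_{5h+k}$ for $0\le k<K$, and this is zero
for $N\le k<K$. So Lemma~\ref{lem:double} gives the first equality in
\begin{align*}
  0&=\sum_{k=0}^{K-1}(k+t)(Z_{k+t}-Z_k)\\
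   &=\sum_{k=0}^{t-1}\bigl((k+K)Z_{k+K}-kZ_k\bigr)-t\sum_{k=0}^{K-1}Z_k
    =t\Bigl(K\sigma-\sum_{k=0}^{K-1}Z_k\Bigr).
\end{align*}
Thus $K\sigma$ is a sum of $K$ signs, and in particular an odd integer.

Every admissible prime is at most $n^{1/14}$, so there are two of them, say
$\ell\ne\ell'$. By Proposition~\ref{prop:matched} we can choose matched products
$\ell p$ and $\ell'p'$ with $p\ne p'$. They are odd, and they are coprime because
$p,p'>n^{0.9}$. It follows that $\sigma$ is a nonzero integer, so $\sigma=\pm1$.
Taking $K=\ell p$, we get $|\sum_{k<K}Z_k|=K$, and hence $Z_0=\cdots=Z_{K-1}$. So
$F$ is constant or alternating on $K\ge N\ge n-r+1$ consecutive indices. By
Lemma~\ref{lem:immunity}(b), it is trivial. \qed

\section{Counting admissible primes}\label{sec:counting}
In this section $X$ is large, $\lambda=\log X$, and $n$ runs over the integers in
$[X,2X]$. We treat large and small $h$ separately.

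\subsection{A power saving}
Fix $\delta=1/20000$ and $\kappa=\delta/12$.

\begin{proposition}\label{prop:power}
Let $h$ be an integer with $\lambda^{32/\kappa}\le h\le X^{1/3}$. For all but
$O(Xh^{-\kappa/8})$ integers $n\in[X,2X]$, the primes admissible for $(n,h,1/32)$
have product greater than $n^2$.
\end{proposition}
\begin{proof}
Put $M=h^{1/8}$, $\eps=h/(4X)$ and $X_0=X/(4M)$. Then $M^\kappa\ge\lambda^4$ and
$X_0\ge X^{0.9}$. For $y\in[X_0,8X_0]$ define
\[
  g(y)=\frac1{\eps y}\sum_{y<p\le(1+\eps)y}\log p .
\]
Here $M^7/16\le\eps y\le X^{1/3}$, and trivially $0\le g(y)\ll\lambda$.

\emph{Step 1: the explicit formula.} The interval $(y,(1+\eps)y]$ is shorter than
$\sqrt y$, so it contains at most one $k$th power for each $k\ge2$. Higher prime
powers thus contribute $O(\lambda^2)=o(\eps y)$. The explicit formula with $T=X$
gives, uniformly in $y$,
\[
  g(y)=1-\sum_{|\gamma|\le X}a_\rho y^{\rho-1}+o(1),\qquad
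  a_\rho=\frac1\eps\int_1^{1+\eps}v^{\rho-1}\,dv,\qquad|a_\rho|\le1 .
\]
Split the zeros with $\beta>1-\delta$ into $O(\lambda)$ vertical strips of width at
most $1/\lambda$. Since $58.05\sqrt\delta<1/2$, the bound \eqref{eq:density} and the
zero-free region show that these zeros contribute
\[
  \ll\lambda^{16}\max_{\lambda^{-3/4}\le s\le\delta}X^{s/2}X_0^{-s}
  \le\lambda^{16}\exp(-0.4\lambda^{1/4})=o(1).
\]
Hence
\begin{equation}\label{eq:gE}
  g(y)=1-E(y)+o(1),\qquad
  E(y)=\sum_{|\gamma|\le X,\ \beta\le1-\delta}a_\rho y^{\rho-1}.
\end{equation}
In particular $E(y)\ll\lambda$ on $[X_0,8X_0]$. Set $E=0$ outside this interval, and
let $\widetilde E(\xi)=\int_0^\infty E(y)y^{-i\xi}\,dy/y$. Plancherel's theorem gives
$\int|\widetilde E(\xi)|^2d\xi\ll\lambda^2$. Integrating term by term gives
\[
  |\widetilde E(\xi)|\ll\sum_{|\gamma|\le X}\frac{X_0^{-\delta}}{1+|\xi-\gamma|}.
\]
This is $\ll X^{-0.9\delta}\lambda^2$ for every real $\xi$, and $\ll X\lambda/|\xi|$ for
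$|\xi|>X^3$.

\emph{Step 2: large values of a short sum.} Put
\[
  \cP(\xi)=\sum_{M<\ell\le2M}\ell^{-1-i\xi},\qquad
  \mathcal U=\{\xi:|\xi|\le X^3,\ |\cP(\xi)|>M^{-\kappa}\}.
\]
We have $|\cP(\xi)|\le\cP(0)\le1$ and $\cP(0)\gg1/\lambda$. Let
$k=\lceil3\lambda/\log M\rceil$, so that $X^3\le M^k\le X^4$ and
$2k\le\lambda\le M^\kappa$. An integer is an ordered product of $k$ primes in at most
$k!$ ways. The squares of the coefficients of $\cP^k$ therefore sum to at most
$k!\,(\sum_{M<\ell\le2M}\ell^{-2})^k\le(k/M)^k$. By the mean value theorem,
\[
  \int_{-X^3}^{X^3}|\cP(\xi)|^{2k}d\xi\ll(2M)^k(k/M)^k=(2k)^k .
\]
So the measure of $\mathcal U$ is
$\ll(2k)^kM^{2\kappa k}\le M^{3\kappa k}\le X^\delta$.

\emph{Step 3: averaging over $\ell$.} The function
$H(x)=\sum_{M<\ell\le2M}E(x/\ell)/\ell$ has transform $\cP(\xi)\widetilde E(\xi)$.
Apply Plancherel's theorem, and split the line into $\mathcal U$, the rest of
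$[-X^3,X^3]$, and the two tails. Steps 1 and 2 give
\[
  \int_0^\infty|H(x)|^2\frac{dx}x
  \ll X^{-0.8\delta}\lambda^4+M^{-2\kappa}\lambda^2+X^{-1}\lambda^2
  \ll M^{-2\kappa}\lambda^2 .
\]
The set of $x\le2X$ with $|H(x)|>\cP(0)/4$ thus has measure
$\ll XM^{-2\kappa}\lambda^4\le XM^{-\kappa}$. So for all but $O(XM^{-\kappa})$ integers
$n\in[X,2X]$, there is a real $x\in[N,N+1]$ with $|H(x)|\le\cP(0)/4$.

\emph{Step 4: conclusion.} Fix such $n$ and $x$. Then $X/2\le x\le2X$, so
$x/\ell\in[X_0,8X_0]$ for $M<\ell\le2M$. By \eqref{eq:gE},
\[
  \sum_{M<\ell\le2M}\frac{g(x/\ell)}\ell\ge\frac{\cP(0)}2 .
\]
The primes $\ell$ with $g(x/\ell)\ge1/4$ contribute at least $\cP(0)/4\gg1/\lambda$, and
each contributes $O(\lambda/M)$. So there are $\gg M/\lambda^2\ge\lambda^2$ of them, and
their product exceeds $n^2$. For each of them, the inclusion
$(x,(1+\eps)x]\subseteq[N,N+h]$ gives
\[
  \theta_\ell\ge\frac{\eps x}{4\ell}\ge\frac h{32\ell}.
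\]
The other two conditions of Definition~\ref{def:admissible} hold for large $X$,
because $M<\ell\le2M$, $h=M^8$ and $M\ge\lambda^4$.
\end{proof}

\subsection{The exponent ten}
For the shortest intervals we use the following result.

\begin{theorem}[Matom\"aki--Ter\"av\"ainen {\cite[Theorem 1.1]{MT23}}]\label{thm:mt}
There are constants $c_0,\delta_0>0$ such that, for $X\ge3$ and for all but
$O(X/(\log X)^{\delta_0})$ integers $x\in[2,X]$, the interval
$(x,x+(\log x)^{2.1}]$ contains at least $c_0(\log x)^{1.1}$ products $\ell p$ of two
primes with $(\log x)^{1.09}<\ell\le(\log x)^{1.1}$.
\end{theorem}

It remains to check that these products use many different primes $\ell$.

\begin{proposition}\label{prop:ten}
There are absolute constants $\eta\in(0,1]$ and $\delta_1>0$ with the following
property. Let $h=\lfloor\lambda^{10}/11\rfloor$. For all but $O(X\lambda^{-\delta_1})$
integers $n\in[X,2X]$, the primes admissible for $(n,h,\eta)$ have product greater
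than $n^2$.
\end{proposition}
\begin{proof}
In this proof $\ell$ runs over the primes in $(\lambda^{1.08},2\lambda^{1.1}]$. By
Mertens' theorem, $\sum_\ell1/\ell\le1$ for large $X$.

Apply Theorem~\ref{thm:mt} with $2X$ in place of $X$. By Markov's inequality, for
all but $O(X\lambda^{-\delta_0})$ values of $n$, at least $h/4$ integers
$x\in[N,N+h/2]$ satisfy its conclusion. Each such $x$ supplies $\gg\lambda^{1.1}$
products $\ell p\in[N,N+h]$, and each product arises from $O(\lambda^{2.1})$ values of
$x$. So there are $\gg h/\lambda$ distinct products, each with $\log p\gg\lambda$. Hence
\begin{equation}\label{eq:first}
  \sum_\ell\theta_\ell\ge2\eta h
\end{equation}
for an absolute constant $\eta\in(0,1]$.

Next fix $\ell$. Primes $p,p'$ lie together in $\cQ_\ell$ for at most $h+1$ values of
$n$, and only if $p,p'\le2X/\ell$ and $|p-p'|\le h/\ell$. By the bound for prime pairs,
the number of such pairs, including those with $p=p'$, is
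\[
  \ll\frac X{\ell\lambda}+\frac h\ell\cdot\frac X{\ell\lambda^2}
  \ll\frac{hX}{\ell^2\lambda^2}.
\]
Thus $\sum_n\theta_\ell^2\ll Xh^2/\ell^2$, and so
$\sum_n\sum_\ell\ell\,\theta_\ell^2\ll Xh^2$. For all but $O(X\lambda^{-0.05})$ values of
$n$ it follows that
\begin{equation}\label{eq:second}
  \sum_\ell\ell\,\theta_\ell^2\le\lambda^{0.05}h^2 .
\end{equation}

Let $n$ satisfy \eqref{eq:first} and \eqref{eq:second}, and let $\mathcal A$ be the set
of $\ell$ with $\theta_\ell\ge\eta h/\ell$. These primes are admissible for large $X$,
since $\ell>\lambda^{1.08}$ and $\ell^7(\log n)^2\ll\lambda^{9.7}=o(h)$. The other primes
contribute at most $\eta h$ to \eqref{eq:first}. By the Cauchy--Schwarz inequality,
\[
  \eta^2h^2\le\Bigl(\sum_{\ell\in\mathcal A}\theta_\ell\Bigr)^2
  \le\lambda^{0.05}h^2\sum_{\ell\in\mathcal A}\frac1\ell
  \le\lambda^{-1.03}h^2|\mathcal A| .
\]
So $|\mathcal A|\ge\eta^2\lambda^{1.03}$, and the product of these primes exceeds $n^2$.
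Take $\delta_1=\min(\delta_0,0.05)$.
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
Let $R(X,r)$ be the number of $n\in[X,2X]$ with $\tau(n)>r$. It is nonincreasing in
$r$, and it vanishes for $r\ge2X$ by \eqref{eq:delta-tau}. Let $X$ be large, and keep
$\lambda=\log X$.

Theorem~\ref{thm:criterion} and Proposition~\ref{prop:ten} give
\begin{equation}\label{eq:small-r}
  R(X,\lambda^{10})\ll X\lambda^{-\delta_1}.
\end{equation}
So $\tau(n)\le(\log n)^{10}$ for all but $o(X)$ integers $n\in[X,2X]$. Summing over
dyadic intervals and using \eqref{eq:delta-tau} proves the first assertion of
Theorem~\ref{thm:main}.

Put $C_1=32/\kappa+1$. Theorem~\ref{thm:criterion} and Proposition~\ref{prop:power},
with $h=\lfloor r/11\rfloor$, give
\begin{equation}\label{eq:large-r}
  R(X,r)\ll Xr^{-\kappa/8}\qquad(\lambda^{C_1}\le r\le X^{1/3}).
\end{equation}
For $\lambda^{10}\le r\le\lambda^{C_1}$, monotonicity and \eqref{eq:small-r} give
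$R(X,r)\ll Xr^{-\delta_1/C_1}$. For $X^{1/3}\le r\le2X$, monotonicity and
\eqref{eq:large-r} give $R(X,r)\ll Xr^{-\kappa/24}$. With
$c=\min(\delta_1/C_1,\kappa/24)$ we conclude that
\[
  R(X,r)\ll Xr^{-c}\qquad(r\ge\lambda^{10}).
\]
The same bound holds for bounded $X\ge1/2$ and all $r\ge1$, because $R(X,r)=0$ unless
$r<2X$. Summing it over the intervals $[X/2^j,X/2^{j-1}]$, $j\ge1$, proves
\eqref{eq:tail}. \qed

\medskip
\emph{Dependence on the cited results.} Theorems~\ref{thm:primes}
and~\ref{thm:criterion} use no analytic number theory. Theorem~\ref{thm:mt} is needed
only for the value of the exponent. The classical facts of Section~\ref{sec:tools}
alone give \eqref{eq:large-r}, and hence Theorem~\ref{thm:main} with $C_1$ in place
of $10$.

\section*{Disclosure of AI tools}
\addcontentsline{toc}{section}{Disclosure of AI tools}
The proofs and the text were produced by Claude, an AI system made by Anthropic.
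They have not been checked in a proof assistant.

\end{document}
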